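\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Rp}{\mathcal R^\perp}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\db}[1]{[\![#1]\!]}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Coro}[Th]{Corollary}

\begin{document}

\title{On the density of blow-up data for the inviscid SQG equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the unforced inviscid SQG equation in $X=L^2\cap B^1_{\infty,1}(\R^2)$, a space of $C^1$ functions in which it is locally well-posed. We prove that every ball of radius $C/T$ in $X$ contains a compactly supported initial value whose solution blows up by time $T$. In particular the blow-up data are dense. The singularities come from a cascade of filament instabilities along a single particle path.
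\end{abstract}

\section{Introduction}

We are concerned with the inviscid SQG equation on $\R^2$,
\begin{equation}\label{sqg}
\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=\Rp\theta:=\nabla^\perp(-\Delta)^{-1/2}\theta,\qquad \theta(0)=\theta_0,
\end{equation}
where $\nabla^\perp=(-\partial_2,\partial_1)$. Constantin, Majda and Tabak \cite{cmt} proposed it as a model for singularity formation in the 3D Euler equation. Inci \cite{inci} wrote it as an analytic geodesic equation on the diffeomorphisms of class $H^s$, $s>2$. He deduced that the time $T$ solution map is nowhere locally uniformly continuous on its domain $U_T$. Here we ask how large this domain is.

We work in the space
\[
X=L^2(\R^2)\cap B^1_{\infty,1}(\R^2).
\]
It contains $H^s$ for all $s>2$, it embeds in $C^1$, and $C_c^\infty$ is dense in it. The operator $\Rp$ is bounded on $X$, and \eqref{sqg} is locally well-posed there; see \cite{wj}, and \cite[Chapter 3]{bcd} for the transport estimates. Thus every $\theta_0\in X$ has a unique maximal solution in $C([0,T^*);X)$, and
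\begin{equation}\label{lower}
T^*(\theta_0)\ge c/\|\theta_0\|_X .
\end{equation}
If $T^*<\infty$, then $\|\theta(t)\|_X\to\infty$ as $t\uparrow T^*$. For $\theta_0\in H^s$, $s>2$, the time $T^*$ is also the lifespan in $H^s$.

By a \emph{Lipschitz solution} on $[0,T]$ we mean a solution in $C([0,T];L^2)$ with bounded $\nabla\theta$. Two Lipschitz solutions satisfy
\begin{equation}\label{l2}
\|\theta(t)-\tilde\theta(t)\|_{L^2}\le e^{t\|\nabla\tilde\theta\|_{L^\infty_{t,x}}}\|\theta(0)-\tilde\theta(0)\|_{L^2}.
\end{equation}
We say that $\theta_0\in X$ \emph{breaks down by time $T$} if it has no Lipschitz solution on $[0,T]$. This implies $T^*(\theta_0)\le T$. The main theorem is the following.

\begin{Th}\label{main}
There is a constant $C$ with the following property. For every $\theta_0\in X$ and $T>0$ there is a compactly supported $\tilde\theta_0\in X$ which breaks down by time $T$ and satisfies
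\[
\|\tilde\theta_0-\theta_0\|_X\le C/T .
\]
In particular the initial values with $T^*<\infty$ are dense in $X$.

In place of this bound one can require $\|\tilde\theta_0-\theta_0\|_{C^1\cap L^2}\le\epsilon$, for any given $\epsilon>0$.
\end{Th}

So the set $U_T=\{\theta_0\in X: T^*(\theta_0)>T\}$ contains no closed ball of radius $C/T$, whatever the center. By \eqref{lower} this is sharp up to the value of $C$. In particular, no global solution has a neighborhood of global solutions.

If the solution has a hyperbolic particle path, the perturbation can be put on that path. We call a solution \emph{smooth} if it is continuous in time with values in every $H^s$. For such a solution, with flow map $\varphi$, and a point $a\in\R^2$ we write
\[
F(t)=d_a\varphi(t),\qquad A(t)=F'(t)F(t)^{-1}=\nabla u(t,\varphi(t,a)).
\]

\begin{Th}\label{saddle}
Let $\theta$ be a global smooth solution and let $\nabla\theta_0(a)=0$. Assume that $A$ and $A'$ are bounded and that $\limsup_{t\to\infty}t^{-1}\log\|F(t)\|>0$. Then for every $\epsilon>0$ there is $w\in X$, supported in $B_\epsilon(a)$, with $\|w\|_X\le\epsilon$ and $T^*(\theta_0+w)<\infty$.
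\end{Th}

\begin{Coro}\label{generic}
Let $f:[0,\infty)\to(0,\infty)$ be continuous. For all $\theta_0$ in a residual subset of $X$, either $T^*<\infty$ or $\sup_t\|\nabla\theta(t)\|_{L^\infty}/f(t)=\infty$.
\end{Coro}

The singular data that we construct are $C^1$ and have $C^1$ velocity. We do not show that they can be taken in $H^s$ with $s>2$, nor that the blow-up is stable. In Theorem \ref{main} the singularity is created far from the bulk of $\theta_0$, so the proof does not carry over to the torus.

Growth of derivatives for \eqref{sqg} was obtained in \cite{kn,hk}. Strong ill-posedness in $H^2$ and $C^k$ was proved in \cite{cm,jk}. For more regular velocity laws, singularities at a boundary were found in \cite{kryz,zlatos}. C\'ordoba and Mart\'inez-Zoroa developed the method of building a singularity from successively finer layers; see \cite{cmipm}. Layer constructions have recently given blow-up from smooth data without a force for the 3D Euler equation (the manuscript of OpenAI presented in \cite{zheng_euler}, and \cite{abc}) and for the porous media equation \cite{zheng_ipm,dai}. In the direction of typical behaviour, \cite{as} proves generic growth in infinite time for 2D Euler, and \cite{ccn} proves density of forces that produce Navier--Stokes blow-up. We know of no earlier density result for singularities of \eqref{sqg}.

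Our construction also proceeds by layers. As in \cite{bl,cm}, we use a large Lagrangian deformation to make a small perturbation steep. In SQG a short wave is not amplified to leading order, so the new layer has to gain its strength in another way. We use the instability of strained filaments, which is well known in geophysics \cite{held,ha}. Scott and Dritschel \cite{sd} observed numerically that it can repeat itself at ever smaller scales.

Suppose that the flow stretches by a large factor $M$ at a critical point of $\theta_0$. There we insert a weak filament with a flat top, carrying a tiny ripple. The stretching carries the ripple slowly through the threshold of instability. It then grows so slowly that we can follow it for a very long time, measured in the time scale of the filament. During this time the velocity has a saddle on the flat top. The saddle stretches by at least $\exp(M^{1/100})$, so the step can be repeated. The step uses only two numbers attached to the surrounding flow, namely $\max\|F\|$ and $\|A\|_{C^1}$, and no symmetry of that flow. This is why it yields density.

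\section{Lagrangian formulation}\label{sec_lag}

This section describes what a very small perturbation at a critical point does to $F$.

Let $F:[0,t_1]\to SL_2(\R)$ be smooth, with $F(0)=I$ and $A=F'F^{-1}$. The function $W(t,F(t)^{-1}x)$ solves SQG in the ambient velocity $A(t)x$ if and only if
\begin{equation}\label{cell}
\partial_tW+R_tW\cdot\nabla W=0,\qquad R_tW:=\mathrm{p.v.}\Big(\nabla^\perp\frac1{2\pi|F(t)\,\cdot\,|}\Big)*W .
\end{equation}
If $f$ is supported in a fixed strip, the integral converges absolutely at infinity and $\|R_tf\|_{L^\infty}\le C_F\|f\|_{C^1}$.

A \emph{filament} for $F$ is a smooth solution $W(t,\xi)$ of \eqref{cell} with the following properties.
\begin{itemize}
\item It is periodic in the direction of a unit vector $e$ and supported in a strip parallel to $e$.
\item It is even in $\xi$, and $W(0,\cdot)$ is constant near $0$.
\item It comes with a smooth family $W^\sigma$, $0\le\sigma\le1$, of solutions with the same period and strip, such that $W^0=0$ and $W^1=W$.
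\end{itemize}
We put
\[
|W|=\max_\sigma\|W^\sigma(0)\|_{C^2},\qquad A_W=A+F\,(\nabla R_tW)(t,0)\,F^{-1},
\]
and define $F_W$ by $F_W'=A_WF_W$, $F_W(0)=I$.

\begin{Prop}\label{insert}
Let $\theta$ be a smooth solution on $[0,t_1]$, $t_1\le1$, with $\nabla\theta_0(a)=0$. Let $W$ be a filament for the corresponding $F$, and let $\epsilon>0$. Then there is $w\in C_c^\infty(B_\epsilon(a))$, constant near $a$, with
\[
\|w\|_X\le C|W|,\qquad \|w\|_{L^2}\le\epsilon,
\]
such that the solution $\tilde\theta$ with initial value $\theta_0+w$ is smooth on $[0,t_1]$ and
\[
\|\tilde A-A_W\|_{C^1}\le\epsilon,\qquad \|\nabla\tilde\theta(t_1)\|_{L^\infty}\ge\|\nabla(W\circ F^{-1})(t_1)\|_{L^\infty}-\epsilon .
\]
Here $\tilde A$ belongs to $\tilde\theta$ and $a$, and $C$ is an absolute constant.
\end{Prop}

We first need a stability lemma. Write $[f]_j=\|\nabla f\|_{C^j}+\|\nabla\Rp f\|_{C^j}$.

\begin{Lemma}\label{approx}
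For all $B,\epsilon>0$ there is $\epsilon'>0$ with the following property. Let $t_1\le1$, let $\theta^\flat\in C^1([0,t_1];H^s)$ for all $s$, and put $E=\partial_t\theta^\flat+\Rp\theta^\flat\cdot\nabla\theta^\flat$. Assume that $[\theta^\flat(t)]_4\le B$ and $\|E(t)\|_{W^{4,4}}\le\epsilon'$ for all $t$. Then the solution $\theta$ with initial value $\theta^\flat(0)$ is smooth on $[0,t_1]$, and $\|\theta(t)-\theta^\flat(t)\|_{C^1}\le\epsilon$. For every $a$ we have $\|A-A^\flat\|_{C^1}\le\epsilon$, where $A^\flat$ is the gradient of $\Rp\theta^\flat$ along its own trajectory from $a$.
\end{Lemma}

\begin{proof}
The difference $f=\theta-\theta^\flat$ satisfies
\[
\partial_tf+(\Rp\theta^\flat+\Rp f)\cdot\nabla f+\Rp f\cdot\nabla\theta^\flat=-E .
\]
The Riesz transforms are bounded on $W^{4,4}\subset C^3$. Hence, with norms in $W^{4,4}$,
\[
\tfrac d{dt}\|f\|\le C(B+\|f\|)\|f\|+\epsilon' .
\]
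So $\|f\|\le C_B\epsilon'$ for small $\epsilon'$. Then $\nabla\theta$ and $\nabla u$ stay bounded, and $\theta$ is smooth on $[0,t_1]$. The two trajectories from $a$ differ by at most $C_B\epsilon'$, and so do $A$ and $A^\flat$.

For the time derivative we use the commutator form of the equation, as in \cite{inci}. Let $k$ be the kernel of $\Rp$, and put
\[
\mathcal B(f,g)(x)=\int k(x-y)\,(v(x)-v(y))\cdot\nabla g(y)\,dy,\qquad v=\Rp f .
\]
Along the respective trajectories,
\[
A'=\nabla\mathcal B(\theta,\theta)-A^2,\qquad (A^\flat)'=\nabla\mathcal B(\theta^\flat,\theta^\flat)+\nabla\Rp E-(A^\flat)^2 .
\]
It therefore suffices to show
\[
\|\nabla^2\mathcal B(f,g)\|_{L^\infty}\le C[f]_2[g]_2,\qquad
\|\nabla\mathcal B(f,g)\|_{L^\infty}+\|\nabla\mathcal B(g,f)\|_{L^\infty}\le C\|f\|_{W^{4,4}}[g]_2 .
\]
Split $k=k_1+k_2$ by a smooth radial cutoff, with $k_1$ supported near $0$. The part with $k_1$ has $C^2$ norm at most $C[f]_2[g]_2$, as one sees by substituting $y\to x-y$. In the part with $k_2$, the derivatives fall on $k_2$ or on $v(x)$. The terms with a derivative on $v(x)$ are at most $C[f]_2[g]_2$, because $\nabla k_2\in L^1$ and $k_2*\nabla g=\nabla\Rp g-k_1*\nabla g$. The remaining term in the first estimate is controlled by $|y|\nabla^2k_2\in L^1$. In the second estimate we use $\nabla k_2\in L^1$ and $v\in L^\infty$ if $f$ is the first argument. If $f$ is the second argument, we use $|y|\nabla k_2\in L^{4/3}$ and $\nabla f\in L^4$.
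\end{proof}

\begin{proof}[Proof of Proposition \ref{insert}]
Take $\chi\in C_c^\infty(\R;[0,1])$ equal to $1$ near $0$. For large $\ell$ put
\[
\sigma(\xi)=\chi(e\cdot\xi/\ell),\qquad W_\ell(t,\xi)=W^{\sigma(\xi)}(t,\xi).
\]
The support of $W_\ell$ has area $O(\ell)$. All derivatives of $W_\ell$ and $R_tW_\ell$ are bounded uniformly in $\ell$. Up to terms $O(1/\ell)$, each derivative of $R_tW_\ell-(R_tW^\sigma)|_{\sigma=\sigma(\xi)}$ is bounded by a constant times
\[
\int_{\text{strip}}|\xi-\xi'|^{-2}\min(1,|\xi-\xi'|/\ell)\,d\xi'=O(\ell^{-1}\log\ell).
\]
So $W_\ell$ solves \eqref{cell} up to an error $E_\ell$ with $\|E_\ell\|_{W^{4,4}}=O(\ell^{-3/4}\log\ell)$.

For $0<r\le1$ the function $\theta^r(t,x)=r^{-1}\theta(t,rx)$ solves \eqref{sqg}. Let $u^r$ be its velocity. It has the particle path $x_r(t)=\varphi(t,a)/r$, with the same $F$ and $A$. Put $\Omega=W_\ell\circ F^{-1}$ and
\[
\theta^\flat(t,x)=\theta^r(t,x)+\Omega(t,x-x_r(t)).
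\]
Then $[\theta^\flat]_4\le B$, with $B$ independent of $\ell$ and $r$. The error of $\theta^\flat$ at the point $x_r+x$ is
\[
E_\ell\circ F^{-1}+\big(u^r(x_r+x)-x_r'-Ax\big)\cdot\nabla\Omega+\Rp\Omega\cdot(\nabla\theta)(t,\varphi(t,a)+rx).
\]
We have $\nabla\theta(t,\varphi(t,a))=0$. So for fixed $\ell$ the last two terms tend to $0$ in $W^{4,4}$ as $r\to0$, uniformly in $t$. Thus Lemma \ref{approx} applies if we take first $\ell$ large and then $r$ small.

In the same limit the relative velocity $\Rp\theta^\flat(x_r+x)-x_r'$ converges to
\[
Ax+F\,(R_tW)(F^{-1}x),
\]
locally uniformly with its derivatives in $(t,x)$. This field vanishes at $x=0$ because $W$ is even. Hence $A^\flat\to A_W$ in $C^1$. Also $\nabla\theta^\flat(x_r+x)\to\nabla(W\circ F^{-1})$ locally uniformly.

Scaling back, we obtain $w(x)=rW_\ell(0,(x-a)/r)$. Its $L^2$ and $L^\infty$ norms tend to $0$ with $r$. Its homogeneous $\dot B^1_{\infty,1}$ norm is at most $C\|w\|_{L^\infty}^{1/2}\|\nabla^2w\|_{L^\infty}^{1/2}\le C|W|$ for large $\ell$.
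\end{proof}

We fix an even profile $\Theta\in C_c^\infty(\R)$ with $\Theta=1$ on $[-1,1]$, $\Theta'<0$ on $(1,2)$ and $\Theta=0$ on $[2,\infty)$. From now on $c$ and $C$ denote positive constants that depend only on $\Theta$, and $\lesssim$ and $\asymp$ refer to such constants. The velocity of $\Theta(y)$ is $(U(y),0)$, where
\[
U(y)=\frac1\pi\int\log|y-y'|\,\Theta'(y')\,dy'=\frac1\pi\int_1^2|\Theta'(y')|\log\Big|\frac{y+y'}{y-y'}\Big|\,dy' .
\]
The function $U$ is smooth, odd, and positive for $y>0$. Moreover $U'(0)>0$.

For every $F$ and $s\in\R$, the function $W=s\,\Theta(e^\perp\cdot\xi)/U'(0)$ is a filament. We call it \emph{flat}. A direct computation gives
\begin{equation}\label{flat}
F_W=F+sV_e(F),\qquad V_e(F)(t)=\Big(\int_0^t\frac{dt'}{|F(t')e|}\Big)F(t)\,e\otimes e^\perp .
\end{equation}
Flat filaments provide the first saddle of the cascade.

\begin{Lemma}\label{start}
For every $m\ge1$ there are $c_m,C_m>0$ with the following property. Let $\theta$ be a smooth solution on $[0,1]$ with $\nabla\theta_0(a)=0$ and $\|A\|_{C^1}\le c_m$, and let $\epsilon>0$. Then there is $w\in C_c^\infty(B_\epsilon(a))$, constant near $a$, with $\|w\|_X\le C_m$ and $\|w\|_{C^1\cap L^2}\le\epsilon$, such that the solution with initial value $\theta_0+w$ is smooth on $[0,1]$ and
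\[
\|\tilde F(1)\|\ge e^m/2,\qquad \|\tilde A\|_{C^1}\le2m .
\]
\end{Lemma}

\begin{proof}
Each $V_e$ is a smooth vector field on the open set of invertible paths in $C^2([0,1];\R^{2\times2})$. Let $e_\pm=(\cos\alpha,\pm\sin\alpha)$ with $\tan\alpha=e^{2y_0}$ and $0<\alpha<\pi/2$. For $F=\diag(e^{y(t)},e^{-y(t)})$ we find
\[
V_{e_-}(F)-V_{e_+}(F)=\sqrt{\sin2\alpha}\,\Big(\int_0^t\frac{dt'}{\sqrt{\cosh2(y(t')-y_0)}}\Big)F\diag(1,-1).
\]
Let $f$ be a finite linear combination of translates of $(\cosh2y)^{-1/2}$. Then there is a finite sum $V=\sum_js_jV_{e_j}$ whose flow on such diagonal paths is $\partial_\sigma y=\int_0^tf(y)\,dt'$. By taking Riemann sums in $y_0$, we can make $f$ as close as we like to the constant $m$ in $C^3_{\rm loc}$. The time one flow of $V$ then maps the constant path $I$ as close as we like to $\diag(e^{mt},e^{-mt})$. Fix such a $V$. Its time one flow maps a neighborhood of $I$ to paths that satisfy the two required inequalities strictly. This determines $c_m$.

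By the Lie--Trotter formula, this flow is the limit as $n\to\infty$ of $n$ rounds of the steps $F\mapsto F+n^{-1}s_jV_{e_j}(F)$. By \eqref{flat} and Proposition \ref{insert}, each step is realized with arbitrarily small error by a perturbation of $X$-norm at most $C|s_j|/n$. The total $X$-norm is at most $C\sum_j|s_j|=:C_m$.

We support each perturbation in a ball on which all earlier ones are constant. Their gradients then have disjoint supports, so $\|\nabla w\|_{L^\infty}\le C_m'/n$. The $L^2$ norm of $w$ is as small as we like, and the $L^\infty$ norm follows by interpolation.
\end{proof}

\section{Instability of a stretched filament}\label{sec_inst}

The next proposition is the step of the cascade. Its proof takes up this section.

\begin{Prop}\label{step}
There are $\mu>0$ and $M_0$ with the following property. Let $F:[0,t_0]\to SL_2(\R)$ be smooth, with $t_0\le1$ and $F(0)=I$. Assume that
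\[
M:=\max_t\|F(t)\|\ge M_0,\qquad \|A\|_{C^1}\le M^\mu .
\]
Then there are $t_1\in(0,t_0]$ and a filament $W$ for $F$ on $[0,t_1]$ such that
\begin{gather*}
|W|\le M^{-1/3},\qquad \|\nabla(W\circ F^{-1})(t_1)\|_{L^\infty}\ge M^{1/3},\\
\|A_W\|_{C^1}\le M^C,\qquad \max_t\|F_W(t)\|\ge\exp(M^{1/100}).
\end{gather*}
\end{Prop}

We will use a small constant $\nu\le1/100$, which is fixed in \eqref{nu} below. We put
\[
\mu=\nu/100,\qquad N=M^{1/6},\qquad \gamma=N^{-1+\nu},
\]
and assume throughout that $M$ is large.

We begin with the threshold of instability. Let $I=[-2,-1]\cup[1,2]$, and let $q=-\Theta'/U$ on $I$ and $q=0$ elsewhere. This function is smooth, even and nonnegative. Let $H=L^2(I,q\,dz)$, with norm $\|\cdot\|$ and with inner product linear in the first argument. For $k>0$ put
\[
\Lambda_k=(k^2-\partial_z^2)^{1/2}\ \text{ on }\R,\qquad \cA_kv=v-\Lambda_k^{-1}(qv).
\]

\begin{Lemma}\label{threshold}
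The operators $\cA_k$ are self-adjoint on $H$. There is $\kappa_c>0$ such that $\cA:=\cA_{\kappa_c}\ge0$ has $0$ as a simple isolated eigenvalue, with a positive even eigenfunction $\phi\in C^\infty(I)$. For $k\ge\kappa_c$ we have $\cA_k\ge c\min(1,k-\kappa_c)$.
\end{Lemma}

\begin{proof}
The kernel of $\Lambda_k^{-1}$ is $\pi^{-1}K_0(k|z-z'|)$, where $K_0$ is the modified Bessel function. It is positive, symmetric and square integrable. By the Perron--Frobenius theorem for integral operators, the largest eigenvalue of $\Lambda_k^{-1}q$ is simple and has a positive normalized eigenfunction $\phi_k$. This eigenfunction is even by symmetry, and smooth because $\Lambda_k^{-1}$ gains a derivative. The eigenvalue tends to $\infty$ as $k\to0$ and is $O(1/k)$ as $k\to\infty$. Its derivative is $-k\langle\Lambda_k^{-3}(q\phi_k),\phi_k\rangle<0$. We let $\kappa_c$ be the value of $k$ at which it equals $1$.
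\end{proof}

The odd function $\phi/U$ is orthogonal to $\phi$. So there is a real odd $\phi_1\in C^\infty(I)$ with $\cA\phi_1=\phi/U$. We put
\[
c_0=\langle\cA\phi_1,\phi_1\rangle>0,\qquad P(v)=c_0^{-1}\langle v,\phi_1/U\rangle .
\]
Then $P(\phi)=1$ and $P(\phi_1)=0$, and
\begin{equation}\label{coercive}
\langle\cA v,v\rangle^{1/2}\asymp\|v-P(v)\phi\| .
\end{equation}

Next we choose the direction and the scales of the filament. Let $(t_1,e)$ maximize $e^{-t}|F(t)e|$ over $t\in[0,t_0]$ and unit vectors $e$. After a rotation we may assume $e=(1,0)$. Write
\[
F(t)=O(t)\begin{pmatrix}\lambda&\lambda g\\0&1/\lambda\end{pmatrix},\qquad O(t)\in SO(2),\quad \lambda(t)=|F(t)e| .
\]
Looking at the symmetric part of $O^TAO$ gives $|\lambda'/\lambda|+|\lambda^2g'|\lesssim M^\mu$. Also $|(\log\lambda)''|\lesssim M^{2\mu}$. By maximality,
\[
\lambda(t_1)\asymp M,\qquad \lambda(t)\le e^{t-t_1}\lambda(t_1),\qquad 1\le\omega:=(\log\lambda)'(t_1)\le M^\mu .
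\]
In particular $t_1\gtrsim M^{-\mu}$. Define
\[
t_c=t_1-\frac{\gamma^2}{\omega},\qquad K=\kappa_c\lambda(t_c)^2,\qquad \tau(t)=\int_{t_c}^t\frac{\varepsilon K}{\lambda(t')}\,dt',
\]
where $\varepsilon>0$ is chosen so that $\tau(t_1)=N$. Then
\begin{equation}\label{eps}
S:=\varepsilon\lambda(t_1)\asymp\omega N^{3-2\nu},\qquad \varepsilon\lesssim M^{-1/2+\mu}.
\end{equation}
We have $\tau_0:=\tau(0)<-1$, and $d\tau/dt\asymp S$ for $-1\le\tau\le N$.

We look for $W$ in the form
\[
W(t,\xi)=\varepsilon\vartheta(\tau,x,y),\qquad x=K(\xi_1+g\xi_2),\quad y=\xi_2,
\]
with $\vartheta$ of period $2\pi$ in $x$. Equation \eqref{cell} becomes
\begin{equation}\label{cell2}
\vartheta_\tau+(by-\Psi_y)\vartheta_x+\Psi_x\vartheta_y=0,\qquad
\nabla\Psi=\nabla G*\vartheta,\qquad G=\frac1{2\pi\sqrt{x^2+\kappa^2y^2}},
\end{equation}
where $\kappa=K/\lambda^2$ and $b=\lambda g'/\varepsilon$. On the Fourier mode $e^{imx}$, $m\ne0$, convolution with $G$ is $\Lambda_{\kappa|m|}^{-1}$. The coefficients satisfy
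\begin{align}
&d:=\kappa_c-\kappa\asymp\gamma^2\tau/N,\qquad |b|\le N^{-5/2} &&\text{for }0\le\tau\le N,\label{c1}\\
&\kappa-\kappa_c\gtrsim t_c-t &&\text{for }0\le t\le t_c,\label{c2}\\
&\frac{|\kappa_\tau|+|b|}{\kappa^2}\,\frac{d\tau}{dt}\lesssim M^\mu,\qquad |\tau_0|+\kappa+|b|\le M^C &&\text{for }0\le t\le t_1.\label{c3}
\end{align}
Only \eqref{c2} needs a comment. For $t\ge t_1-cM^{-2\mu}$ we have $(\log\lambda)'\ge1/2$. For smaller $t$ we have $\log(\lambda(t_c)/\lambda(t))\ge t_1-t-2\gamma^2\ge(t_1-t)/2$.

We describe $\vartheta$ by its level curves, as in contour dynamics \cite{rodrigo}. Let $h(\tau,x,z)$, $z\in I$, be small in $C^1$ with respect to $(x,z)$. Define
\begin{equation}\label{levels}
\vartheta(\tau,x,z+h(\tau,x,z))=\Theta(z),
\end{equation}
with $\vartheta=1$ between the two layers and $\vartheta=0$ outside them. Then $\nabla\vartheta\,dy=\Theta'(z)(-h_x,1)\,dz$. Write $\Delta f=f(x,z)-f(x-s,z')$. Equation \eqref{cell2} holds if
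\begin{equation}\label{contour}
h_\tau+b(z+h)h_x=\int_\R\int_IG(s,z-z'+\Delta h)\,\Theta'(z')\,\Delta h_x\,dz'\,ds,
\end{equation}
where the integral in $s$ is an improper one.

We expand $G$ in its second variable. Then \eqref{contour} reads $h_\tau=\cL h+\sum_{k\ge1}\cN_k(h,\dots,h)$, where
\begin{align*}
\cL h&=-(U+bz)h_x-\partial_xG*(\Theta'h),\\
\cN_k(f_0,\dots,f_k)&=\int_\R\int_I\frac{\partial_y^kG(s,z-z')}{k!}\,\Theta'(z')\,\Delta\partial_xf_0\prod_{j=1}^k\Delta f_j\,dz'\,ds,
\end{align*}
and where $-bf_1\partial_xf_0$ is to be added for $k=1$. For $h=U^{-1}v(\tau,z)e^{imx}$ the linear equation $h_\tau=\cL h$ is
\begin{equation}\label{lin}
v_\tau=\cL_mv:=-im\,(U\cA_{\kappa|m|}+bz)\,v,\qquad \cL_0=0 .
\end{equation}
We measure its solutions in the norms
\[
\|v\|_{(m)}=\|v\|\quad(|m|\ne1),\qquad \|v\|_{(\pm1)}=N^{-1}|P(v)|+\|v-P(v)\phi\| .
\]
The growth of the mode $m=1$ will be described by the solution of
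\[
\alpha''=c_1d(\tau)\,\alpha,\qquad \alpha(0)=1,\quad \alpha'(0)=1/N,\qquad c_1=c_0^{-1}\kappa_c\langle\Lambda_{\kappa_c}^{-3}(q\phi),\phi\rangle>0 .
\]
From \eqref{c1} and the Riccati equation for $\alpha'/\alpha$ we get, on $[0,N]$,
\begin{equation}\label{alpha}
\frac1{2N}\le\frac{\alpha'}{\alpha}\le C\gamma,\qquad \alpha(N)\ge\exp(cN^\nu).
\end{equation}

\begin{Lemma}\label{linear}
Let $v$ solve \eqref{lin}.
\begin{enumerate}
\item[(i)] For all $m$ and all $s,\tau\in[\tau_0,0]$ we have $\|v(\tau)\|\le\exp(CM^\mu\log M)\|v(s)\|$.
\item[(ii)] For $|m|\ne1$ and $s,\tau\in[0,N]$ we have $\|v(\tau)\|\lesssim\|v(s)\|$.
\item[(iii)] For $|m|=1$ and $0\le s\le\tau\le N$ we have $\|v(\tau)\|_{(1)}\lesssim N^{2\nu}\frac{\alpha(\tau)}{\alpha(s)}\|v(s)\|_{(1)}$.
\item[(iv)] The solution $v_*$ with $m=1$ and $v_*(0)=\phi+i\phi_1/N$ satisfies, on $[0,N]$,
\[
P(v_*)=\alpha\,(1+O(N^{-1/2})),\qquad \|v_*-P(v_*)\phi\|\lesssim N^{-1+2\nu}\alpha .
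\]
\end{enumerate}
\end{Lemma}

\begin{proof}
We may assume $m\ne0$. We use Arnold's energy--Casimir form $Q=\langle\cA_{\kappa|m|}v,v\rangle$; see \cite{ak}. The term $U\cA_{\kappa|m|}v$ in \eqref{lin} does not contribute to $Q_\tau$. From the symbols we see that $\partial_\kappa\Lambda_{\kappa|m|}^{-1}$ and $m[z,\Lambda_{\kappa|m|}^{-1}]$ have norm at most $C\kappa^{-2}$ on $L^2(\R)$. So \eqref{c3} gives
\[
|dQ/dt|\lesssim M^\mu\|v\|^2 .
\]
For $|m|\ge2$ we have $Q\asymp\|v\|^2$ at all times. This gives (i) for these $m$. It also gives (ii), since $M^\mu(t_1-t_c)\le1$.

For $|m|=1$ and $t<t_c$ we have $Q\gtrsim(t_c-t)\|v\|^2$ by \eqref{c2}. We use this for $\tau\le-1$, where $t_c-t\gtrsim1/S$. For $-1\le\tau\le0$ the operator $\cL_m$ has norm at most $C$. This proves (i).

For (iii) and (iv) it suffices to take $m=1$. Put
\[
p_0=P(v),\qquad p_1=-ic_0^{-1}\langle v,\phi/U\rangle,\qquad \rho=\langle\cA v,v\rangle^{1/2}.
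\]
By \eqref{coercive} we have $|p_1|\lesssim\rho$ and $\|v\|\lesssim|p_0|+\rho$. Moreover $\cA_\kappa=\cA-d\,\kappa_c\Lambda_{\kappa_c}^{-3}q+O(d^2)$. Using $\cA\phi_1=\phi/U$, $\cA\phi=0$ and \eqref{c1}, we obtain
\begin{align*}
p_0'&=p_1+O(\gamma^2\|v\|),\\
p_1'&=c_1d\,p_0+O(\gamma^2\rho+N^{-5/2}\|v\|),\\
\rho'&=O(\gamma^2\|v\|).
\end{align*}
The system $p_0'=p_1$, $p_1'=c_1d\,p_0$ has a propagator with nonnegative entries, and $(\alpha,\alpha')$ is a solution. So by \eqref{alpha} the two entries in the first row of the propagator from $s$ to $\tau$ are at most $\alpha(\tau)/\alpha(s)$ and $2N\alpha(\tau)/\alpha(s)$.

Let $(\bar p_0,\bar p_1)$ solve this system with the values $(p_0,p_1)$ at time $s$. Let $Z_0$ and $Z_1$ be the suprema of $|p_0|/\alpha$ and $\rho/\alpha$ over $[s,N]$. Since $N\gamma^2=N^{-1+2\nu}$, Duhamel's formula gives
\begin{gather*}
Z_1\lesssim\frac{\rho(s)}{\alpha(s)}+N^{-1+2\nu}Z_0,\qquad
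\frac{|\bar p_0|}{\alpha}\lesssim\frac{|p_0(s)|+N\rho(s)}{\alpha(s)},\\
\frac{|p_0-\bar p_0|}{\alpha}\lesssim N^{2\nu}Z_1+N^{-1/2}Z_0\lesssim N^{2\nu}\frac{\rho(s)}{\alpha(s)}+N^{-1/2}Z_0 .
\end{gather*}
Thus $Z_0\lesssim N\|v(s)\|_{(1)}/\alpha(s)$, and (iii) follows. For $v_*$ and $s=0$ we have $\bar p_0=\alpha$ and $\rho(0)\lesssim1/N$. This gives (iv).
\end{proof}

We solve \eqref{contour} by a power series $h=\sum_{n\ge1}h^{(n)}$, where
\begin{equation}\label{rec}
h^{(n)}_\tau=\cL h^{(n)}+\cN^{(n)},\qquad \cN^{(n)}=\sum_{k\ge1}\ \sum_{n_0+\dots+n_k=n}\cN_k(h^{(n_0)},\dots,h^{(n_k)}).
\end{equation}
Here $h^{(n)}$ contains only the modes $e^{imx}$ with $|m|\le n$ and $m\equiv n$ mod $2$. The recursion preserves this property. For $f=\sum_mf_m(z)e^{imx}$ with $f_m\in C^1(I)$ we put
\begin{gather*}
|f|_*=\sum_m\big((1+|m|)\|f_m\|_\infty+N^{-1}\|f_m'\|_\infty\big),\qquad \tn{f}=\sum_m\|Uf_m\|_{(m)},\\
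\db{f}_n=s_n^{-1}\big(n^2|f|_*+Nn^{5/2}\tn{f}\big),\qquad
s_n=\begin{cases}N^{-1}&n\text{ even},\\N^{-3/2}&n\text{ odd}.\end{cases}
\end{gather*}
In the next statement $N\ge2$ is a free parameter, and the norms are formed with it.

\begin{Prop}\label{nonlinear}
There is $C_0$, depending only on $\Theta$, with the following property. Let $J=[\tau_-,\tau_+]$ have length at most $N$. Let $L\ge2+\log N$ and $\varsigma=L^{-C_0}$. Let $\beta:J\to(0,1]$ satisfy $\beta'\ge\beta/(4N)$. Assume the following.
\begin{enumerate}
\item[(a)] On $J$ we have $\kappa\ge\kappa_c/2$ and $|\kappa-\kappa_c|+|b|\le L/N$.
\item[(b)] For $s\le\tau$ in $J$, the solutions of \eqref{lin} satisfy $\|v(\tau)\|_{(m)}\le L\|v(s)\|_{(m)}$ if $|m|\ne1$, and $\|v(\tau)\|_{(m)}\le L(\beta(\tau)/\beta(s))^2\|v(s)\|_{(m)}$ if $|m|=1$.
\item[(c)] We have $\db{h^{(n)}(\tau_-)}_n\le\varsigma^2\beta(\tau_-)^n$ for all $n\ge1$, and $N^{5/2}\tn{h^{(1)}}\le\varsigma^2\beta$ on $J$.
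\end{enumerate}
Then the solutions of \eqref{rec} satisfy $\db{h^{(n)}}_n\le\varsigma\beta^n$ on $J$ for all $n\ge1$. Their sum is a $C^1$ solution of \eqref{contour}.
\end{Prop}

We postpone the proof to the Appendix. Now we fix $\nu\le1/100$ so small that
\begin{equation}\label{nu}
(6C_0+3)\nu<1/20 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{step}]
Let $\delta=N^{-7/4}$. On $[\tau_0,N]$ we take
\[
h^{(1)}=-\frac{\delta}{\alpha(N)U}\operatorname{Re}(v_*e^{ix}),
\]
and we solve \eqref{rec} with $h^{(n)}(\tau_0)=0$ for $n\ge2$. All $h^{(n)}$ are real. They satisfy $h^{(n)}(\tau,-x,-z)=-h^{(n)}(\tau,x,z)$, because $h^{(1)}(0)$ does and the equations preserve this symmetry.

\emph{The stable phase.} Put $L_0=\exp(M^{2\mu})$. By \eqref{alpha}, and since $2\mu<\nu/6$, the number $\alpha(N)$ exceeds any fixed power of $L_0$ when $M$ is large. Write \eqref{lin} for $v_*$ as
\[
\partial_\tau v_*+i(U+bz)v_*=iU\Lambda_\kappa^{-1}(qv_*).
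\]
The right side gains one derivative in $z$. So Lemma \ref{linear}(i), \eqref{c3} and induction on the number of derivatives give
\begin{equation}\label{seed}
\|v_*(\tau)\|_{C^2(I)}\le L_0\qquad(\tau_0\le\tau\le0).
\end{equation}
The same argument shows that $v_*$ is smooth.

We apply Proposition \ref{nonlinear} on $[\tau_0,0]$. In place of $N$ we use a power $N_0\ge|\tau_0|+N$ of $M$, and we take $L=L_0$ and $\beta=\alpha(N)^{-3/4}e^{\tau/N_0}$. The assumptions follow from \eqref{c2}, \eqref{c3}, Lemma \ref{linear}(i) and \eqref{seed}. Passing back from the norms with $N_0$ to those with $N$ costs a factor $M^C$ that does not depend on $n$. Thus
\begin{equation}\label{match}
\db{h^{(n)}(0)}_n\le M^C\alpha(N)^{-3n/4}.
\end{equation}

\emph{The unstable phase.} We apply Proposition \ref{nonlinear} on $[0,N]$ with
\[
L=N^{3\nu},\qquad \beta=N^{-1/5}\big(\alpha/\alpha(N)\big)^{1/2}.
\]
Assumptions (a) and (b) follow from \eqref{c1} and Lemma \ref{linear}(ii),(iii). The first part of (c) follows from \eqref{match}. For the second part, Lemma \ref{linear}(iv) and \eqref{nu} give
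\[
N^{5/2}\tn{h^{(1)}}\lesssim N^{-1/4+2\nu}\,\alpha/\alpha(N)\le N^{-\nu}\varsigma^2\beta .
\]
So $h$ exists on $[\tau_0,N]$. On $[0,N]$ the even terms of the series have total $H$-norm $O(N^{-2}\beta^2)$, and the odd terms with $n\ge3$ have total $H$-norm $O(N^{-3/2}\beta^3)$. Therefore, on $[0,N]$,
\begin{equation}\label{shape}
\|h\|_\infty\lesssim N^{-7/5},\qquad
\sup_x\Big\|Uh+\frac{\delta}{\alpha(N)}\operatorname{Re}\big(P(v_*)e^{ix}\big)\phi\Big\|\lesssim N^{-2}.
\end{equation}

\emph{$W$ is a filament.} Through \eqref{levels} we obtain an even $C^1$ solution $W$ of \eqref{cell}. It is supported in $|\xi_2|\le3$ and constant on $|\xi_2|\le1/2$. Its initial value is smooth.

Equation \eqref{cell} on the cylinder is a transport equation whose velocity is divergence free and given by a Calder\'on--Zygmund operator. So the local $H^s$ theory, the estimate \eqref{l2} with a constant in the exponent, and the continuation criterion in terms of $\|\nabla W\|_{L^\infty}$ hold with the same proofs as for \eqref{sqg}; see \cite{cmt}. It follows that $W$ coincides with the smooth solution, and that the latter exists up to time $t_1$.

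All the upper bounds used for existence remain true if $\delta$ is replaced by a number in $[0,\delta]$. This joins $W$ smoothly to the flat filament $\varepsilon\Theta(\xi_2)$, which we join to $0$ by its multiples. Since $K\lesssim M^2$, \eqref{seed} and \eqref{eps} give $|W|\lesssim\varepsilon$, and so $|W|\le M^{-1/3}$.

At time $t_1$ the function $W\circ F^{-1}$ drops from $\varepsilon$ to $0$ within a distance $3/\lambda(t_1)$. So its gradient reaches $S/3\ge M^{1/3}$.

Finally, $\nabla R_tW(t,0)$ is the integral of $W-\varepsilon$ over $|\xi_2|\ge1/2$ against a kernel. This kernel and its time derivative are bounded by $M^C|\xi|^{-3}$. Also $|W|+|\partial_tW|\le M^C$. Hence $\|A_W\|_{C^1}\le M^C$.

\emph{The saddle.} Let $N-1/\gamma\le\tau\le N$. Then $\alpha(\tau)\asymp\alpha(N)$ by \eqref{alpha}. For a smooth function $k(y)$, \eqref{levels} gives
\[
\int k\,(\vartheta-\Theta)\,dy=-\int_I\Theta'(z)\int_z^{z+h}k(y)\,dy\,dz .
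\]
We apply this to the second derivatives of $G$. For $1/2\le|y|\le3$ they are smooth and decay like $|x|^{-3}$. Since $-\Theta'=qU$, \eqref{shape} and Lemma \ref{linear}(iv) give, at the origin,
\begin{gather*}
\Psi_{xx}=\frac{\delta\operatorname{Re}P(v_*)}{\alpha(N)}\,\Lambda_\kappa^{-1}(q\phi)(0)+O(N^{-2})\asymp\delta,\\
b-\Psi_{yy}=U'(0)+O(N^{-1})\asymp1,\qquad \Psi_{xy}=O(N^{-1}).
\end{gather*}
Tangent vectors at the origin evolve by
\[
\zeta_\tau=\begin{pmatrix}-\Psi_{xy}&b-\Psi_{yy}\\ \Psi_{xx}&\Psi_{xy}\end{pmatrix}\zeta .
\]
The off-diagonal entries are positive, so the positive quadrant is invariant. Since $N^{-1}$ is much smaller than $\sqrt\delta$, in this quadrant we have
\[
(\sqrt\delta\,\zeta_1+\zeta_2)_\tau\ge c\sqrt\delta\,(\sqrt\delta\,\zeta_1+\zeta_2).
\]
Over our interval this quantity grows by at least $\exp(c\sqrt\delta/\gamma)=\exp(cN^{1/8-\nu})$.

The passage from $(x,y)$ to physical coordinates is linear, and it and its inverse have norm at most $M^C$. Also $\|F_W^{-1}\|=\|F_W\|$. Hence
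\[
\max_t\|F_W\|^2\ge M^{-C}\exp(cN^{1/8-\nu})\ge\exp(2M^{1/100}).\qedhere
\]
\end{proof}

\section{Blow-up}\label{sec_blow}

If $\theta$ solves \eqref{sqg}, so does $T\theta(Tt,x)$. Thus $\theta_0$ breaks down by time $T$ exactly when $T\theta_0$ breaks down by time $1$, and we may work on the unit time interval. Both theorems rest on the following criterion.

\begin{Prop}\label{criterion}
There is $M_1$ with the following property. Let $\theta$ be a smooth solution on $[0,1]$ with $\nabla\theta_0(a)=0$, and assume that
\[
M=\max_t\|F(t)\|\ge M_1,\qquad \|A\|_{C^1}\le M^\mu .
\]
Then for every $\epsilon>0$ there is $w\in X$, supported in $B_\epsilon(a)$, such that $\|w\|_X\le CM^{-1/3}$ and $\theta_0+w$ breaks down by time $1$.
\end{Prop}

\begin{proof}
We construct smooth solutions $\theta^n$ on decreasing intervals $[0,T_n]$. Each has $a$ as a critical point of its initial value, and its matrices satisfy
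\[
\mathsf M_n:=\max\|F_n\|\ge M_1,\qquad \|A_n\|_{C^1}\le\mathsf M_n^\mu .
\]
We start with $\theta^0=\theta$ and $T_0=1$. Given $\theta^n$, Propositions \ref{step} and \ref{insert} provide $T_{n+1}\le T_n$ and $w_n\in C_c^\infty(B_{\epsilon/2}(a))$ with $\|w_n\|_X\le C\mathsf M_n^{-1/3}$. The solution $\theta^{n+1}$ with initial value $\theta^n(0)+w_n$ satisfies
\[
\mathsf M_{n+1}\ge\tfrac12\exp(\mathsf M_n^{1/100}),\qquad
\|A_{n+1}\|_{C^1}\le2\mathsf M_n^C,\qquad
\|\nabla\theta^{n+1}(T_{n+1})\|_{L^\infty}\ge\tfrac12\mathsf M_n^{1/3}.
\]
For large $M_1$ this gives $\mathsf M_{n+1}\ge8\mathsf M_n$ and $\|A_{n+1}\|_{C^1}\le\mathsf M_{n+1}^\mu$. So the induction continues.

We still have the freedom to make each $w_n$ as small in $L^2$ as we like. The Lipschitz seminorm is lower semicontinuous on $L^2$. So by \eqref{l2} there is $\epsilon_n>0$, depending only on $\theta^{n+1}$, with the following property. Every Lipschitz solution on $[0,1]$ whose initial value is within $\epsilon_n$ of $\theta^{n+1}(0)$ in $L^2$ has Lipschitz constant at least $\frac14\mathsf M_n^{1/3}$ at time $T_{n+1}$. In the course of the induction we require
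\[
\|w_j\|_{L^2}\le2^{-j}\min_{n<j}\epsilon_n\qquad(j\ge1).
\]

The series $w=\sum_nw_n$ converges in $X$, and $\|w\|_X\le CM^{-1/3}$. For every $n$ we have $\|\theta_0+w-\theta^{n+1}(0)\|_{L^2}\le\epsilon_n$. Since $\mathsf M_n\to\infty$, the initial value $\theta_0+w$ has no Lipschitz solution on $[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By scaling we may take $T=1$. After an arbitrarily small change in $X$, we may assume $\theta_0\in C_c^\infty$. If $T^*(\theta_0)\le1$, then $\nabla\theta$ is unbounded on $[0,T^*)$ by the criterion of \cite{cmt}. By \eqref{l2}, $\theta_0$ itself then breaks down by time $1$.

Otherwise $\theta$ is smooth on $[0,1]$. The velocity is bounded, and $\nabla u$, $\nabla^2u$ and $\partial_t\nabla u$ tend to $0$ at infinity, uniformly in time. So for $a$ far from the origin we have $\nabla\theta_0(a)=0$, and $\|A\|_{C^1}$ is as small as we like.

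Fix $m$ with $e^m/2\ge M_1$ and $2m\le(e^m/2)^\mu$. Take $a$ with $\|A\|_{C^1}\le c_m$, and apply Lemma \ref{start} and then Proposition \ref{criterion}. The total perturbation has compact support and $X$-norm at most $C_m+C$. This proves the first statement.

The $C^1\cap L^2$ norm of the perturbation from Lemma \ref{start} is arbitrarily small. That of the perturbation from Proposition \ref{criterion} is at most $Ce^{-m/3}$. So the last statement follows by taking $m$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{saddle}]
The solution $T\theta(Tt,x)$ on $[0,1]$ has $\|A\|_{C^1}=O(T^2)$. Along a sequence $T\to\infty$, its value of $M$ grows at least exponentially in $T$. So Proposition \ref{criterion} applies for large $T$ in this sequence. Scaling back, we obtain a perturbation of $\theta_0$ with $X$-norm at most $CT^{-1}M^{-1/3}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
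Let $Z_n$ be the set of $\theta_0\in X$ that have a solution in $C([0,\infty);L^2)$ with $\|\nabla\theta(t)\|_{L^\infty}\le nf(t)$ for all $t$. If a sequence in $Z_n$ converges in $X$, then by \eqref{l2} the solutions converge in $L^2$, locally uniformly in time. The limit is a solution with the same bound. So $Z_n$ is closed. By Theorem \ref{main} it has empty interior. Hence $\bigcup_nZ_n$ is meagre.
\end{proof}

\appendix

\section{Proof of Proposition \ref{nonlinear}}

In this appendix $C$ does not depend on $C_0$. Since $L\ge2+\log N$, constants and $\log N$ can be absorbed into powers of $L$. We first estimate the multilinear terms on single Fourier modes.

\begin{Lemma}\label{multi}
For $0\le j\le k$ let $f_j$ be a $C^1$ function of $z$ times $e^{im_jx}$, where $|m_j|\le n_j$ and $n_j\ge1$. Put $f=\cN_k(f_0,\dots,f_k)$ and $\Gamma=L^{Ck}N^{k-1}$. Under assumption (a),
\[
\|f\|_\infty\le\Gamma\prod_j|f_j|_*,\qquad \|\partial_zf\|_\infty\le n_0N\,\Gamma\prod_j|f_j|_*,
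\]
and, for $1\le i\le k$,
\[
\|f\|\le\Gamma\,n_0\|f_0\|\prod_{j\ne0}|f_j|_*,\qquad
\|f\|\le\Gamma\,n_0^{1/2}\|f_i\|\prod_{j\ne i}|f_j|_* .
\]
\end{Lemma}

\begin{proof}
The term $bf_1\partial_xf_0$ clearly satisfies these bounds. For the integral put $r=|(s,z-z')|$ and $\eta=\min(1,Nr)$. We have
\[
\frac{|\partial_y^kG|}{k!}\le\frac{(CL)^{k+1}}{r^{k+1}},\qquad
|\Delta f_j|\lesssim\eta\,|f_j|_*,\qquad
|\Delta\partial_xf_0|\lesssim\min(1,n_0\eta)\,|f_0|_* .
\]
For $k\ge1$ and $p\ge k-\frac12$, integration over the strip gives
\begin{equation}\label{strip}
\int_\R\int_{|z-z'|\le4}\eta^p\,r^{-k-1}\,dz'\,ds\lesssim N^{k-1}\log N .
\end{equation}
The first bound follows with $p=k$.

For the second bound we differentiate under the integral. If $\partial_z$ falls on $\Delta\partial_xf_0$, that factor becomes at most $n_0N|f_0|_*$, and we use \eqref{strip} with $p=k$. In the other terms we use $|\Delta\partial_xf_0|\lesssim n_0\eta|f_0|_*$. If $\partial_z$ falls on $\Delta f_j$, that factor becomes at most $N|f_j|_*$, and again $p=k$. If it falls on the kernel, we use \eqref{strip} with $k+1$ in place of both $k$ and $p$. All these integrals converge absolutely.

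For the third bound we use $|\Delta\partial_xf_0|\le n_0(|f_0(z)|+|f_0(z')|)$. For the fourth we use
\[
|\Delta f_i|\le|f_i(z)|+|f_i(z')|,\qquad |\Delta\partial_xf_0|\lesssim(n_0\eta)^{1/2}|f_0|_* .
\]
Both bounds then follow from \eqref{strip} and Young's inequality, because $\|\Theta'f_i\|_{L^2}\lesssim\|f_i\|$ and $\|f\|\lesssim\|f\|_{L^2(I)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nonlinear}]
We argue by induction on $n$. Put $D=\varsigma^2s_nn^{-2}\beta^n$. Since $\beta'\ge\beta/(4N)$, we have
\begin{equation}\label{time}
\int_{\tau_-}^\tau D(s)\,ds\le\frac{4N}{n}D(\tau),\qquad
\int_{\tau_-}^\tau\frac{\beta(\tau)^2}{\beta(s)^2}D(s)\,ds\le\frac{12N}{n}D(\tau),
\end{equation}
the second inequality for $n\ge3$. Let $h_m$ and $f_m$ be the Fourier coefficients of $h^{(n)}$ and $\cN^{(n)}$.

\emph{The source term.} We claim that
\begin{equation}\label{source}
\sum_m\|f_m\|_\infty\le\frac{L^CD}{N},\qquad
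\sum_m\|f_m'\|_\infty\le L^CnD,\qquad
\sum_m\|f_m\|\le\frac{L^Cn^{1/2}D}{N^2}.
\end{equation}
For $n=1$ there is nothing to prove. For $n\ge2$ we use Lemma \ref{multi} and the induction hypothesis, together with
\[
\sum_{n_0+\dots+n_k=n}\ \prod_jn_j^{-p}\le C^kn^{-p}\quad(p=2,\tfrac32),\qquad
\sum_{k\ge1}L^{Ck}\varsigma^{k+1}\le2L^C\varsigma^2 .
\]
The last inequality holds for large $C_0$. If $n$ is odd, then at least one $n_j$ is odd. So in all cases $N^{k-1}\prod_js_{n_j}\le N^{-1}s_n$. This gives the first two bounds in \eqref{source}.

For the third bound, suppose first that some $n_i$ is even. We put the $H$-norm on that factor. It has no modes $\pm1$, so the $H$-norms of its coefficients, multiplied by $n_i$, sum to at most
\[
C\varsigma N^{-1}s_{n_i}n_i^{-3/2}\beta^{n_i}.
\]
This gains the required factor $N^{-1}$. The possible factor $n_0^{1/2}$ is absorbed by summing with $p=3/2$.

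Now suppose that all $n_j$ are odd. Then $N^{k-1}\prod_js_{n_j}=N^{-(k+5)/2}$. This is at most $N^{-2}s_n$, because $k\ge2$ when $n$ is odd. So the $L^\infty$ bound is enough in this case. This proves \eqref{source}.

\emph{The weighted $L^2$ norm.} From (b), (c), \eqref{time} and \eqref{source}, Duhamel's formula gives
\begin{equation}\label{l2bound}
\tn{h^{(n)}}\le L^CN^{-1}n^{-1/2}D .
\end{equation}
For $n=2$ we use here that the modes $\pm1$ are absent. For $n=1$ the bound is part of (c).

\emph{The supremum norm.} We have
\begin{equation}\label{transport}
\partial_\tau h_m+im(U+bz)h_m=-im\Lambda_{\kappa|m|}^{-1}(\Theta'h_m)+f_m,
\end{equation}
where the first term on the right is absent for $m=0$. By the Cauchy--Schwarz inequality in Fourier variables, $\|\Lambda_k^{-1}g\|_\infty\lesssim k^{-1/2}\|g\|_{L^2}$. So by \eqref{l2bound} and \eqref{source}, the $L^\infty$ norms of the right sides for $|m|\ne1$ sum to at most $L^CD/N$. Integrating with \eqref{time}, we get
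\[
\sum_{|m|\ne1}(1+|m|)\|h_m\|_\infty\le L^CD .
\]

For $|m|=1$ write $v=Uh_m=P(v)\phi+v^\circ$. Since $\cA\phi=0$, assumption (a) gives $\|\cL_m\phi\|_\infty\lesssim L/N$. Hence
\[
|P(v_\tau)|\lesssim\|v_\tau\|\lesssim L\|v\|_{(1)}+\|f_m\|_\infty .
\]
Now $v^\circ_\tau=\cL_mv^\circ+P(v)\cL_m\phi+Uf_m-P(v_\tau)\phi$, and therefore
\[
\|v^\circ_\tau+im(U+bz)v^\circ\|_\infty\lesssim L\|v\|_{(1)}+\|f_m\|_\infty\le L^CD/N .
\]
Thus $\|v^\circ\|_\infty\le L^CD$. Also $|P(v)|\le N\|v\|_{(1)}\le L^CD$ by \eqref{l2bound}. Altogether
\begin{equation}\label{supbound}
\sum_m(1+|m|)\|h_m\|_\infty\le L^CD .
\end{equation}

\emph{The derivative in $z$.} The kernel of $\partial_z\Lambda_k^{-1}$ is odd and bounded by $C/|z|$, uniformly in $k$. We split it at $|z|=1/(nN)$. For $g\in C^1(\R)$ supported in $I$ this gives
\[
\|\partial_z\Lambda_k^{-1}g\|_{L^\infty(I)}\lesssim\log(nN)\|g\|_\infty+(nN)^{-1}\|g'\|_\infty .
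\]
Differentiating \eqref{transport}, we obtain
\[
\|\partial_\tau h_m'+im(U+bz)h_m'\|_\infty\lesssim(L+\log n)\,|m|\,\|h_m\|_\infty+N^{-1}\|h_m'\|_\infty+\|f_m'\|_\infty .
\]
Since $J$ has length at most $N$, Gronwall's inequality with \eqref{supbound}, \eqref{source} and \eqref{time} gives $N^{-1}\sum_m\|h_m'\|_\infty\le L^CD$.

Together with \eqref{l2bound} and \eqref{supbound}, this yields
\[
\db{h^{(n)}}_n\le L^C\varsigma^2\beta^n\le\varsigma\beta^n
\]
if $C_0$ is large. The induction is complete.

The series $\sum_nh^{(n)}$ therefore converges in $C^1$ with respect to $(x,z)$, and its sum satisfies $|\Delta h|\lesssim\varsigma r$. So the Taylor expansion of $G$ in \eqref{contour} converges. By \eqref{source}, \eqref{supbound} and \eqref{transport}, the series of time derivatives converges uniformly as well. Summing \eqref{rec} over $n$ gives \eqref{contour}.
\end{proof}

\end{document}
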